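\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Sticky Kakeya sets and the convex Wolff axioms\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

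\begin{document}
\maketitle

\begin{abstract}
A set of tubes obeys the convex Wolff axioms if no convex set contains too many of them. We prove, for every $n$, that a set of $\delta$-tubes in $\RR^n$ which obeys these axioms at every scale has a union of essentially maximal volume. Nothing is assumed about the directions of the tubes.

This form of the sticky Kakeya theorem is due to Wang and Zahl for $n=3$. For $n=4$ it was obtained by Wang and Zakharov, after Rai Choudhuri had proved the dimension bound $3.25$ for sticky Kakeya sets. Our proof uses entropy and the Balog--Szemer\'edi--Gowers theorem. It needs no earlier Kakeya, projection or sum-product estimate.
\end{abstract}

\section{Introduction}

A \textit{Kakeya set} is a compact subset of $\RR^n$ that contains a unit segment in each direction, and the Kakeya conjecture asserts that its Hausdorff dimension is $n$. Davies \cite{davies} settled the planar case, and Wolff \cite{wolff} proved the bound $(n+2)/2$. In their work on $\RR^3$, Katz, \L aba and Tao \cite{klt} isolated a self-similarity property called stickiness. Following Wang and Zahl \cite{wz1}, a Kakeya set is \textit{sticky} if its segments can be chosen on a family of lines of packing dimension $n-1$. Wang and Zahl proved that sticky Kakeya sets in $\RR^3$ have dimension $3$, and then used the sticky case to settle the conjecture in $\RR^3$ \cite{wz2,wz3}.

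In $\RR^4$, Rai Choudhuri \cite{rc} proved that sticky Kakeya sets have dimension at least $3.25$, by combining the trilinear estimate of Guth and Zahl \cite{gz} with the planebrush of Katz and Zahl \cite{kz}. Much has happened since. Wang and Zakharov \cite{wzak} proved the sticky Kakeya theorem in $\RR^4$, assuming only convex Wolff axioms. A manuscript of OpenAI \cite{openai} treats all Kakeya sets in $\RR^4$. Kulkarni \cite{kul}, who gives a geometric proof of the bound $0.6037\,n+O(1)$ for sticky sets, reports that another OpenAI manuscript proves the local smoothing conjecture, and with it the Kakeya conjecture, in all dimensions.

The sticky theorem used in \cite{wz2,wz3,gwz} is, however, not a special case of the Kakeya conjecture, because it makes no assumption on directions. It is this theorem that we extend to all dimensions.

Put $d=n-1$. For $x=(a,v)\in[0,1)^{2d}$ let
\[
\pi_tx=a+tv,\qquad l_x=\{(\pi_tx,t):0\le t\le1\}.
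\]
Scales are powers of $2$. A \textit{$\rho$-tube} is a set $\bigcup_{x\in Q}l_x$, where $Q\subset[0,1)^{2d}$ is a dyadic cube of side $\rho$. It is convex and has volume $\sim\rho^d$. If $\TT$ is a set of $\delta$-tubes, then $\TT_\rho$ denotes the set of their ancestors at scale $\rho$, and $\TT[T_\rho]$ denotes the set of descendants of $T_\rho$ in $\TT$.

\begin{defi}\label{cwa}
A set $\TT$ of $\delta$-tubes is \textit{Katz--Tao at every scale} with error $M$ if, for all $\rho\in[\delta,1]$ and all convex $C\subset\RR^n$,
\begin{equation}\label{kt}
\#\{T\in\TT_\rho:T\subset C\}\le M\rho^{-d}|C|.
\end{equation}
It is \textit{Frostman at every scale} with error $M$ if, for all such $\rho,C$ and all $T_\rho\in\TT_\rho$,
\[
\#\{T\in\TT[T_\rho]:T\subset C\}\le M\rho^{-d}|C|\,\#\TT[T_\rho].
\]
\end{defi}

These are the convex Wolff axioms at every scale of \cite{wz3,gwz}, written for dyadic tubes.

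\begin{theo}\label{main}
Let $n\ge2$ and $\epsilon>0$. There are $\eta,\delta_0>0$ such that the following holds for $\delta\le\delta_0$. Let $\TT$ be a nonempty set of $\delta$-tubes in $\RR^n$, with measurable sets $Y(T)\subset T$ satisfying $\sum_T|Y(T)|\ge\delta^\eta\sum_T|T|$.
\begin{enumerate}[(a)]
\item If $\TT$ is Katz--Tao at every scale with error $\delta^{-\eta}$, then $\big|\bigcup_TY(T)\big|\ge\delta^\epsilon\sum_T|T|$.
\item If $\TT$ is Frostman at every scale with error $\delta^{-\eta}$, then $\big|\bigcup_TY(T)\big|\ge\delta^\epsilon$.
\end{enumerate}
\end{theo}

\begin{cor}\label{dimcor}
\begin{enumerate}[(a)]
\item Let $L\subset[0,1)^{2d}$ be nonempty. Suppose that, for all $\eta>0$ and all $\rho$, the $\rho$-tubes whose cubes meet $L$ satisfy \eqref{kt} with $M=O_\eta(\rho^{-\eta})$. Then $\dim_H\bigcup_{x\in L}l_x=\dim_HL+1$.
\item Sticky Kakeya sets in $\RR^n$ have Hausdorff dimension $n$.
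\end{enumerate}
\end{cor}

Both bounds in Theorem \ref{main} are sharp up to the factor $\delta^\epsilon$. To our knowledge, Theorem \ref{main} and Corollary \ref{dimcor}(a) are new for $n\ge5$. In Corollary \ref{dimcor}(b) we claim only a new proof. The Kakeya conjecture says that a typical horizontal slice of a family of lines is large whenever its slice at infinity, the set of directions, is large. Theorem \ref{main} has no large slice to start from, and we know of no way to deduce it from the Kakeya conjecture or its maximal version.

For $n\ge4$ the convex axioms at the single scale $\delta$ do not suffice, because of tubes near a quadric hypersurface (see \cite{zahl}). In that setting one expects to need the polynomial Wolff axioms of \cite{gz}, and we prove nothing about it. We also obtain no explicit value of $\eta$.

\subsection{A sketch of the proof}

The slice at height $t$ is the image under $\pi_t$ of a measure on the space of lines. In Section \ref{ms} we reduce Theorem \ref{main} to a more general projection theorem. We then pass to an extremal example and factor out of each slice as many directions as possible along which it is full. Write $(X,y)\in\RR^w\times\RR^k$ for a point of the slice, where $y$ lists the full directions. By extremality, the set of values of $X$ contains no segments, in a quantitative sense.

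In Section \ref{cases} we compare nearby heights. The relevant variation of $X$ is governed by a rational function of the height. In the \textit{flat} case this function vanishes, and linear algebra produces convex sets to which the Wolff axioms apply. In the \textit{twisting} case its leading term shows that the values of $X$ are almost invariant under translation by
\[
F(\sigma)y+\sigma z.
\]
Here $\sigma$ is a rescaled height, $z$ is a linear function of the line, and $F$ is a matrix-valued function with no known regularity.

Section \ref{add} shows that $F$ must be linear and that $z$ is then a linear function of $y$. First, $F$ is approximately additive, so it commutes with multiplication by $1/2$. Such multipliers can be passed back and forth between $F$ and the map $y\mapsto z$, and in $O(\log\log(1/\delta))$ steps one reaches all real multipliers. The main difficulty is that each step may lose a factor $\delta^{-o(1)}$. We control the total loss by a potential function on convex bodies. Section \ref{pf} uses this to exclude the twisting case.

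Extremal examples and the grain structure of their slices come from \cite{klt,wz1}. The use of local entropy and saturated directions follows Hochman and Shmerkin \cite{hs} and Hochman \cite{hoch}. Comparing nearby projections of a regular set through a sumset is an idea found in work of Orponen \cite{orp} and Wu \cite{wu}. Reaching all real numbers from $1/2$ is in the spirit of the sum-product argument of Guth, Katz and Zahl \cite{gkz}.

\section{Framework}\label{fw}

We write $\BB_\rho$ for the closed ball of radius $\rho$ about $0$, $\Pi_V$ for the orthogonal projection onto $V$, and $\cN(E,\rho)$ for the number of dyadic $\rho$-cubes meeting $E$. Logarithms are in base $2$. When $\delta^\alpha$ is used as a side length, it is rounded down to a power of $2$. The notation $\lesssim$ allows a constant factor independent of $\delta$.

The main argument concerns sequences of configurations with $\delta\to0$. We fix a non-principal ultrafilter on the indices and take all limits along it. Statements need only hold for a set of indices in the ultrafilter. Dimensions and exponents are fixed, while other objects may depend on the index. We write $A\la B$ if $A\le\delta^{-o(1)}B$, and $A\approx B$ if also $B\la A$. An estimate that holds for every sequence of choices from some family holds uniformly over the family, since it applies to a nearly worst choice at each index. We use this without comment.

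A number or matrix is \textit{tame} if its norm is $\la1$, and \textit{negligible} if its norm is at most $\delta^c$ for some fixed $c>0$. A tame number which is not negligible has a tame inverse. So the tame numbers modulo the negligible ones form a field $\FF$. A tame matrix that is invertible over $\FF$ has a tame inverse. A subspace of $\FF^k$ lifts to a real subspace of the same dimension, by lifting a basis in reduced echelon form. A tame map that vanishes on the former is negligible on the latter.

For a random vector $\xi$, let $[\xi]_\alpha$ be the dyadic $\delta^\alpha$-cube containing it. Let $H$ be Shannon entropy and put
\[
\HH(\cdot)=\lim H(\cdot)/\log(1/\delta).
\]
The chain rule and the other Shannon inequalities hold for $\HH$. We say that $\omega$ \textit{determines} $\xi$ if each value of $\omega$ is compatible with $\la1$ values of $\xi$. In that case $\HH(\xi\mid\omega)=0$.

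Given a probability measure $\mu$, a \textit{random point of $E$} has law $\mu|_E/\mu(E)$, and $E$ is \textit{dense} if $\mu(E)\ga1$. A subset $S'$ of a finite set $S$ is \textit{large} if $\#S'\ga\#S$.

\begin{lem}\label{unif}
\begin{enumerate}[(a)]
\item If $\HH(\xi)\le s$, then $\xi$ takes $\la\delta^{-s}$ values on some event of probability $\ga1$.
\item Let $\xi_1,\xi_2,\dots$ be functions on a dense set $E$, each with $\delta^{-O(1)}$ values. There is a dense $E'\subset E$ in which, for each $i$, all nonempty fibres of $\xi_i$ have measure $\approx\delta^{s_i}$. Here $s_i=\HH(\xi_i)$ for a random point of $E'$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By Markov's inequality, the values of probability at least $\delta^{s+\gamma}$ have total probability $\gtrsim\gamma$. Let $\gamma\to0$ slowly.

(b) Consider the first $I$ functions, where $I\to\infty$ slowly. Dyadic pigeonholing gives a dense $E_1\subset E$ and numbers $m_i$ such that each fibre of $\xi_i$ meeting $E_1$ has measure in $[m_i,2m_i)$. There are at most $1/m_i$ such fibres. Repeatedly delete from $E_1$ any fibre of any $\xi_i$ whose remaining measure is less than $m_i\mu(E_1)/(2I)$. At most half of $E_1$ is lost, and we let $E'$ be the rest.
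\end{proof}

We quote three facts about finite subsets $A,S,S'$ of an abelian group, all of size $\delta^{-O(1)}$. Let $\mathsf E(A,S)$ be the number of solutions of $a+s=a'+s'$ with $a,a'\in A$ and $s,s'\in S$.
\begin{enumerate}[({A}1)]
\item $S$ is covered by at most $\#(S+S')/\#S'$ translates of $S'-S'$.
\item If $\mathsf E(S,S)\ga(\#S)^3$, then some large $S'\subset S$ has $\#(S'+S')\la\#S'$.
\item Suppose $\mathsf E(A,S)\ga\#A\,(\#S)^2$. Then there are a finite symmetric set $J$ and a large $A'\subset A$ such that $J+J$ is covered by $\la1$ translates of $J$, $\#(A'+J)\la\#A'$, and some translate of $J$ contains a large subset of $S$.
\end{enumerate}
The first two are Ruzsa's covering lemma and the Balog--Szemer\'edi--Gowers theorem \cite[Chapter 2]{tv}. The third is the asymmetric Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.35]{tv}, with its parameter $\varepsilon$ tending slowly to $0$.

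\section{Discretization and multi-scale structure}\label{ms}

\begin{defi}
Let $u:[0,1]\to[0,\infty)$ be nondecreasing, with $u(0)=0$. A Borel probability measure $\mu$ on $[0,1)^{2d}$ is \textit{$(\delta,u,\eta)$-admissible} if
\begin{equation}\label{adm}
\mu\{x\in Q:\dist(x-x_0,V\times V)\le\delta^\beta\}\le\delta^{u(\beta)-u(\alpha)-(\beta-\alpha)\dim V-\eta}\mu(Q)
\end{equation}
for all $0\le\alpha\le\beta\le1$, all dyadic $\delta^\alpha$-cubes $Q$, all $x_0\in\RR^{2d}$ and all subspaces $V\subset\RR^d$.
\end{defi}

\begin{theo}\label{goal}
For $d\ge1$ and $\epsilon>0$ there are $\eta,\delta_0>0$ with the following property. Let $\delta\le\delta_0$ and let $\mu$ be $(\delta,u,\eta)$-admissible. Then, for all but at most $\delta^{\eta-1}$ values $t\in\delta\ZZ\cap[0,1]$, every Borel set $E$ with $\mu(E)\ge\delta^\eta$ satisfies
\[
\cN(\pi_tE,\delta)\ge\delta^{\epsilon-u(1)}.
\]
\end{theo}

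\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{goal}]
In case (a) we first refine $\TT$. Discard the tubes with $|Y(T)|<\delta^\eta|T|/2$. Put $I=\lceil1/\eta\rceil$. By pigeonholing from the finest scale upwards, arrange that for each $i\le I$ all ancestors at scale $\delta^{i/I}$ have the same number of descendants, up to a factor $O_\eta(1)$. This keeps a fraction at least $\delta^{2\eta}$ of the tubes. Define $u$ by $\delta^{-u(i/I)}=\#\TT_{\delta^{i/I}}$ and linear interpolation. In case (b), put $u(\alpha)=d\alpha$.

Let $\mu$ be normalized Lebesgue measure on the union of the cubes of the tubes. In case (a), each $\delta^\alpha$-cube has measure $0$ or $\delta^{u(\alpha)+O(\eta)}$. If $\dim V=m$, then all $\delta^\beta$-tubes whose cubes meet the set in \eqref{adm} lie in one convex set of volume $\lesssim\delta^{\alpha m+\beta(d-m)}$. So in both cases Definition \ref{cwa} shows that $\mu$ is $(\delta,u,O(\eta))$-admissible.

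For $t\in\delta\ZZ\cap[0,1)$, let $E_t$ be the union of the cubes of those $T$ with $|Y(T)\cap(\RR^d\times[t,t+\delta])|\ge c\delta^{\eta+n}$, where $c$ is a small constant. Then $\mu(E_t)\gtrsim\delta^\eta$ for $\gtrsim\delta^{\eta-1}$ values of $t$. If $\eta$ is small enough, Theorem \ref{goal} gives $\cN(\pi_tE_t,\delta)\ge\delta^{\epsilon/2-u(1)}$ for half of these values. Summing over the corresponding slabs,
\[
\Big|\bigcup_TY(T)\Big|\gtrsim\delta^{2\eta+\epsilon/2}\,\delta^{d-u(1)}.
\]
This proves both parts.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dimcor}]
(a) The union is a Lipschitz image of $L\times[0,1]$, which gives the upper bound. For the lower bound we may assume $\dim_HL>0$. Take $0<s<\dim_HL$. Cover the union by small dyadic cubes, $n_j$ of which have side $2^{-j}$. Let $L_j$ be the set of $x\in L$ for which the cubes of side $2^{-j}$ cover a fraction at least $j^{-2}$ of $l_x$. The sets $L_j$ cover $L$. Hence for some $j$, with $\delta=2^{-j}$, we have $\cN(L_j,\delta)\gtrsim j^{-2}\delta^{-s}$. For each corresponding tube $T$, let $Y(T)$ be the part of $T$ within $O(\delta)$ of the $n_j$ cubes. Theorem \ref{main}(a) gives $n_j\gtrsim j^{-2}\delta^{\epsilon-s-1}$. So the dimension is at least $s+1-2\epsilon$.

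(b) Fix $\eta>0$. After a countable decomposition of the family of lines and an affine change of variables, the Kakeya set contains $l_x$ for all $x$ in a set $L$ such that $\cN(L,\rho)\lesssim\rho^{-d-\eta}$ and the slopes $v$ of $L$ have positive outer measure. The same pigeonholing gives $\gtrsim j^{-2}\delta^{-d}$ tubes with distinct slope cubes and $|Y(T)|\gtrsim j^{-2}|T|$. Discard each tube that has an ancestor, at some scale $\rho$, with fewer than $\delta^{2\eta}(\rho/\delta)^d$ descendants. Only $O(j\delta^{\eta-d})$ tubes are lost, and now at most $\delta^{-2\eta}$ ancestors at any scale share a slope cube.

A convex set $C$ containing $\rho$-tubes with $m$ distinct slope cubes has $|C|\gtrsim|C-C|\gtrsim m\rho^d$. So our tubes are Katz--Tao at every scale with error $O(\delta^{-2\eta})$, and we conclude as in (a).
\end{proof}

The rest of the paper proves Theorem \ref{goal}. We allow a further projection of each slice, which may depend arbitrarily on the height.

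\begin{defi}
Let $0\le m\le d$. An \textit{$m$-system with excess $h$} consists of a sequence $\delta\to0$, a fixed $d$-Lipschitz function $u$, $(\delta,u,o(1))$-admissible measures $\mu$, sets $\Theta\subset\delta\ZZ\cap[0,1]$ with $\#\Theta\ga\delta^{-1}$, and, for $t\in\Theta$, Borel sets $E_t\subset[0,1)^{2d}$ and $m$-dimensional subspaces $W_t\subset\RR^d$. We require that, uniformly in $t$,
\[
\mu(E_t)\ga1,\qquad\cN(\Pi_{W_t}\pi_tE_t,\delta)\la\delta^{-u(1)-h}.
\]
Let $h(m)$ be the infimum of the possible excesses.
\end{defi}

Nothing changes if $u$ may vary along the sequence. Indeed, \eqref{adm} with $V=\RR^d$ gives $u(\beta)-u(\alpha)\le d(\beta-\alpha)+o(1)$, so the functions converge uniformly to a $d$-Lipschitz limit. A diagonal argument now shows that the infimum $h(m)$ is attained. Clearly $-d\le h(m)\le m$. If Theorem \ref{goal} failed, there would be a $d$-system with negative excess. So we must show that
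\begin{equation}\label{aim}
h(d)\ge0.
\end{equation}

Let $w$ be the smallest integer at which $h(m)-m$ is minimal. Put $h=h(w)$ and $k=d-w$. Then
\begin{equation}\label{choice}
h(m)-h\ge m-w,\quad\text{with strict inequality if }m<w.
\end{equation}
If $w=0$, then $h(d)\ge h(0)+d\ge0$. So assume $w\ge1$.

Call $E$ \textit{dense at level $\alpha$} if $\mu(E)\ga\mu(E^\alpha)>0$, where $E^\alpha$ is the union of the dyadic $\delta^\alpha$-cubes meeting $E$. Such a set is also dense at all higher levels. We write
\[
\varphi(\alpha)=u(\alpha)+h\alpha.
\]

\begin{prop}\label{extr}
There is a $w$-system with excess $h$ that has the following property. Let $t\in\Theta$, let $0\le\alpha\le\beta\le1$, and let $V\subset\RR^d$ have dimension $m$. If $x$ is a random point of a set $E\subset E_t$ that is dense at level $\alpha$, then
\begin{equation}\label{low}
\HH\big([\Pi_V\pi_tx]_\beta\mid[x]_\alpha\big)\ge\varphi(\beta)-\varphi(\alpha)+(h(m)-h)(\beta-\alpha).
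\end{equation}
\end{prop}

\begin{proof}
Take any $w$-system with excess $h$. Fix $m$ and rational numbers $\alpha<\beta$ and $\gamma>0$. Let $s$ be the right side of \eqref{low}. Given $\eta>0$, a height $t$ and a $\delta^\alpha$-cube $Q$, call $E\subset E_t\cap Q$ \textit{bad} if $\mu(E)\ge\delta^\eta\mu(Q)>0$ and
\[
\cN(\Pi_V\pi_tE,\delta^\beta)\le\delta^{-s+\gamma(\beta-\alpha)}
\]
for some $V$ of dimension $m$. Remove bad sets from each $E_t\cap Q$ until none is left. Let $r_t$ be the total measure removed from $E_t$.

We claim that $\delta\sum_tr_t\le\delta^\eta$ for some fixed $\eta>0$. If this inequality fails, then a single cube $Q$ contains bad sets for at least $\delta^{\eta-1}$ heights. Rescale $Q$ to the unit cube and put $\delta'=\delta^{\beta-\alpha}$. The normalized image of $\mu|_Q$ is $(\delta',u',o(1))$-admissible, where
\[
u'(\tau)=\frac{u(\alpha+\tau(\beta-\alpha))-u(\alpha)}{\beta-\alpha}.
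\]
Round the heights to $\delta'\ZZ$. This leaves $\gtrsim\delta^\eta/\delta'$ of them and changes covering numbers by a bounded factor. Keep one bad set for each. If this were possible for every $\eta$, a diagonal argument would give an $m$-system with excess $h(m)-\gamma$. This proves the claim.

Enumerate the tuples $(m,\alpha,\beta,\gamma)$, and perform the removals for the first $I$ of them. If $I\to\infty$ slowly enough, then for half of the $t\in\Theta$ the set $E_t$ keeps half of its measure. Keep only these heights. In the new system, every $E\subset E_t\cap Q$ with $\mu(E)\ga\mu(Q)>0$ satisfies $\cN(\Pi_V\pi_tE,\delta^\beta)\ga\delta^{-s}$.

Now let $E\subset E_t$ be dense at level $\alpha$. With probability $1-o(1)$, the cube $Q=[x]_\alpha$ satisfies $\mu(E\cap Q)\ga\mu(Q)$. Lemma \ref{unif}(a), applied in each such cube, gives \eqref{low} for rational $\alpha,\beta$. The general case follows by approximating $[\alpha,\beta]$ from inside.
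\end{proof}

We fix this system from now on. Let $x$ be a random point of a dense subset of $E_t$. Apply \eqref{low} with $V=W_t$ on $[0,\alpha]$ and on $[\alpha,1]$. Since the total entropy is at most $\varphi(1)$, the chain rule gives
\begin{equation}\label{eq}
\HH([\Pi_{W_t}\pi_tx]_\alpha)=\varphi(\alpha)\qquad(0\le\alpha\le1).
\end{equation}

\section{Flat and twisting cases for extremal systems}\label{cases}

We first choose a base height.

\begin{lem}\label{base}
There are $t_0\in\Theta$ and a dense $P_0\subset E_{t_0}$ such that, for all dyadic $r\in[\delta,1]$, each $x\in P_0$ lies in $E_t$ for $\ga r/\delta$ values $t\in\Theta\cap[t_0,t_0+r]$.
\end{lem}

\begin{proof}
Let $\Theta(x)=\{t\in\Theta:x\in E_t\}$. Put $\lambda=\delta\int\#\Theta(x)\,d\mu\ga1$ and $\lambda'=\lambda/(10\log(1/\delta))$. Call $t\in\Theta(x)$ \textit{$r$-poor} if $\#(\Theta(x)\cap[t,t+r])<\lambda'r/\delta$. An interval of length $r$ contains fewer than $\lambda'r/\delta$ such heights, as one sees from the first of them. So at most $\lambda/(2\delta)$ heights are $r$-poor for some $r$. Averaging over $x$ and $t$ finishes the proof.
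\end{proof}

From now on we write $a$ for $\pi_{t_0}x$. Thus $(a,v)$ are still linear coordinates, and $\pi_{t_0+\tau}x=a+\tau v$. This change preserves the subspaces $V\times V$. Put $W=W_{t_0}$, and write
\[
a=(X,y)\in W\times W^\perp=\RR^w\times\RR^k.
\]
For a subspace $Z\subset\RR^{2d}$ let $x_Z=\Pi_Z(a,v)$. Choose $Z\supset W\times\{0\}$ \emph{of maximal dimension} for which there are $c\in(0,1]$ and a dense $P\subset P_0$ with
\begin{equation}\label{Z}
\cN(\{x_Z:x\in P\},\delta^c)\la\delta^{-\varphi(c)}.
\end{equation}
The subspace $W\times\{0\}$ qualifies, so this is possible. Informally, $x_Z$ collects the linear functions of the line that can be recovered from $X$.

\begin{lem}\label{indep}
Let $x$ be a random point of a dense subset of $P$, and let $0\le\alpha\le\beta\le c$.
\begin{enumerate}[(a)]
\item $\HH([x_Z]_\alpha)=\HH([X]_\alpha)=\varphi(\alpha)$.
\item If $[x]_\alpha$ determines $\omega$, then $\HH(\omega\mid[x_Z]_\beta)=\HH(\omega\mid[x_Z]_\alpha)$.
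\item $\HH([y]_\alpha\mid[x_Z]_\beta)=k\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{low},
\[
\HH([x_Z]_\beta\mid[x_Z]_\alpha)\ge\HH([x_Z]_\beta\mid[x]_\alpha)\ge\varphi(\beta)-\varphi(\alpha).
\]
Add these inequalities for $[0,\alpha]$, $[\alpha,\beta]$ and $[\beta,c]$. By \eqref{Z}, all of them are equalities. Together with \eqref{eq} this gives (a). It also shows that $[x_Z]_\beta$ and $[x]_\alpha$ have zero normalized mutual information given $[x_Z]_\alpha$, which gives (b).

The pair $([x_Z]_\alpha,[y]_\alpha)$ determines $[a]_\alpha$, and $\HH([a]_\alpha)\ge\varphi(\alpha)+k\alpha$ by \eqref{low} and \eqref{choice}. Since $\HH([y]_\alpha)\le k\alpha$, part (c) follows from (a) and (b).
\end{proof}

The coordinates of $x_Z$ and $y$ are linearly independent over $\FF$. Otherwise the entropy in (c) would be at most $(k-1)\alpha$ for small $\alpha$. Complete them to tame coordinates $(x_Z,y,y')$ on $\RR^{2d}$ with tame inverse. Up to tame linear functions of $x_Z$, we have
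\begin{equation}\label{v}
\Pi_Wv=A_0y+B_0y',\qquad\Pi_{W^\perp}v=A_1y+B_1y'
\end{equation}
with tame matrices. Define matrices $R_j$ by
\[
R(\tau)=\tau B_0-\tau^2A_0(I+\tau A_1)^{-1}B_1=\sum_{j\ge1}R_j\tau^j.
\]
Thus $R_1=B_0$ and $R_j=\pm A_0A_1^{j-2}B_1$ for $j\ge2$. We are in the \textit{flat case} if every $R_j$ is negligible, and in the \textit{twisting case} otherwise.

The next lemma is the only place where the bound \eqref{adm} is applied. Its linear algebra is the familiar fact, going back to Kronecker, that a singular pencil of matrices compresses a subspace.

\begin{lem}\label{flat}
In the flat case, \eqref{aim} holds.
\end{lem}

\begin{proof}
Over $\FF$, let $U\subset\FF^k$ be the sum of the ranges of $A_1^iB_1$ for $i\ge0$, and let $m=\dim U$. Then $B_0=0$, $A_0U=0$ and $A_1U\subset U$, and $U$ contains the range of $B_1$. Lift $U$ to a subspace $V\subset W^\perp\subset\RR^d$.

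By \eqref{v}, the vector $\omega=(\Pi_{V^\perp}a,\Pi_{V^\perp}v)$ is, up to a negligible error, a tame linear function of $x_Z$ and the $k-m$ coordinates of $y$ orthogonal to $V$. So for a random point of $P$ and small $\alpha>0$,
\[
\HH([\omega]_\alpha)\le\varphi(\alpha)+(k-m)\alpha.
\]
By \eqref{adm} for the unit cube, each value of $[\omega]_\alpha$ has probability $\la\delta^{u(\alpha)-m\alpha}$. Hence $\HH([\omega]_\alpha)\ge u(\alpha)-m\alpha$. It follows that $h+k\ge0$, and $h(d)\ge h+k$ by \eqref{choice}.
\end{proof}

In the twisting case, let $j$ be least such that $R_j$ is not negligible. Choose $c'>0$ with $|R_i|\le\delta^{c'}$ for $i<j$, and $\ell>0$ with $(2j+2)\ell<\min(c,c')$. Put
\[
\Delta=\delta^\ell,\qquad r=\Delta^2,\qquad\theta=r^j,\qquad\beta_0=2j\ell,\qquad z=R_jy'.
\]
Thus $\theta\sim\delta^{\beta_0}$. For $t=t_0+\tau$ with $0\le\tau\le r$, put $\sigma_t=(\tau/r)^j$. Then
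\begin{equation}\label{R}
R(\tau)=\theta\sigma_tR_j+O(\theta\Delta).
\end{equation}

\begin{lem}\label{twist}
Let $t\in\Theta\cap[t_0,t_0+r]$ be such that $P\cap E_t$ is dense. There are coordinates on $W_t$, tame and with tame inverse, in which $\Pi_{W_t}\pi_tx$ becomes
\begin{equation}\label{model}
X_t=X+M_tx_Z+\theta(F_ty+\sigma_tz)+O(\theta\Delta).
\end{equation}
Here $|M_t|\la r$ and $F_t$ is tame.
\end{lem}

\begin{proof}
Let $x$ be a random point of $P\cap E_t$.

\underline{Claim}: Suppose that, in some such coordinates and for some $\beta\in[0,c)$,
\[
X_t=MX+\delta^\beta Fy+M'x_Z+\delta^\beta M''x.
\]
Suppose that $M,F$ are tame, $M',M''$ are negligible, and $(M\ F)$ has rank $w$ over $\FF$. Then $F$ is negligible.

Assume instead that $F$ has rank $m\ge1$ over $\FF$. After row operations, the first $w-m$ rows of $F$ are negligible. The corresponding rows of $M$ are independent over $\FF$, and they span a subspace $V\subset W$ of dimension $w-m$. Take $\gamma>0$ small. The variable $[x_Z]_\beta$ determines $[X_t]_\beta$. Given $[x_Z]_\beta$, the variable $[X_t]_{\beta+\gamma}$ determines $[\Pi_Va]_{\beta+\gamma}$. Given $[x_Z]_{\beta+\gamma}$, it determines $[Fy]_\gamma$. So \eqref{eq}, \eqref{low} and Lemma \ref{indep}(c) give
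\begin{align*}
\varphi(\beta+\gamma)-\varphi(\beta)&\ge\HH([X_t]_{\beta+\gamma}\mid[x_Z]_\beta)\\
&\ge\HH([\Pi_Va]_{\beta+\gamma}\mid[x]_\beta)+\HH([Fy]_\gamma\mid[x_Z]_{\beta+\gamma})\\
&\ge\varphi(\beta+\gamma)-\varphi(\beta)+(h(w-m)-h+m)\gamma.
\end{align*}
This contradicts \eqref{choice} and proves the claim.

First let the rows of $(M\ F)$ be an orthonormal basis of $W_t$, and take $\beta=0$. Since $\pi_tx=a+O(r)$, the claim shows that $F$ is negligible. So we may use the coordinates $X_t=(I\ \Gamma)\pi_tx$, where $\Gamma=M^{-1}F$ is negligible. Put $G=\tau A_0+\Gamma(I+\tau A_1)$. Substituting \eqref{v} gives
\[
X_t=X+M_tx_Z+Gy+\big(R(\tau)+\tau G(I+\tau A_1)^{-1}B_1\big)y',\qquad|M_t|\la r.
\]
If $|G|=\delta^{\beta+o(1)}$ with $\beta<\beta_0$, then by \eqref{R} the coefficient of $y'$ is $\delta^\beta$ times a negligible matrix. This contradicts the claim with $F=\delta^{-\beta}G$. Hence $F_t=G/\theta$ is tame, and \eqref{model} follows from \eqref{R}.
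\end{proof}

\section{A linearity theorem}\label{add}

This section depends only on Section \ref{fw}. Let $\Delta=2^{-N}$ be a fixed positive power of $\delta$. Fix $w\ge1$, $k\ge0$ and $\kappa\in(0,1]$. For $g=(\sigma,F)\in\RR\times\RR^{w\times k}$ and $b=(y,z)\in\RR^k\times\RR^w$, write
\[
gb=Fy+\sigma z.
\]

\begin{prop}\label{lin}
Let $\cA\subset\Delta\ZZ^w$, $\cB\subset\Delta\ZZ^k\times\Delta\ZZ^w$ and $\cG\subset\Delta\ZZ\times\Delta\ZZ^{w\times k}$ be nonempty sets whose elements are tame. Assume the following.
\begin{enumerate}[(i)]
\item If $\cA'\subset\cA$ is large, $\Delta\le\rho\le1$, and $f\in\RR^w$ has $|f|\ge\rho$, then
\[
|\cA'+\BB_\rho+[0,1]f|\ga(|f|/\rho)^\kappa\,|\cA+\BB_\rho|.
\]
\item The coordinate $\sigma$ is injective on $\cG$, and $\#\cG\ga\Delta^{-1}$. Each value of $y$ is taken by $\la\Delta^k\#\cB$ elements of $\cB$.
\item For each $g\in\cG$ there is a large subset of $\cA\times\cB$ whose image under $(\xi,b)\mapsto\xi+gb$ meets $\la\#\cA$ dyadic $\Delta$-cubes.
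\end{enumerate}
Then there are a tame matrix $F_*$ and large sets $\cG'\subset\cG$ and $\cB'\subset\cB$ such that
\[
\diam\{F-\sigma F_*:(\sigma,F)\in\cG'\}\la\Delta^{1/4},\qquad\diam\{z+F_*y:(y,z)\in\cB'\}\la\Delta^{1/4}.
\]
\end{prop}

The proof occupies the rest of the section.

\subsection{Absorbed sets}

By (iii) and Cauchy--Schwarz, $\xi+g(b-b')$ lies within $O(\Delta)$ of $\cA$ for a large set of $(g,\xi,b,b')\in\cG\times\cA\times\cB^2$. Fix a popular $b'$, and translate $\cB$ so that $b'=0$. Let $s(g,b)$ be $gb$ rounded to $\Delta\ZZ^w$, plus a suitable fixed lattice vector of length $O(\Delta)$. For a large set of pairs $(g,b)$, the set $\cA\cap(\cA-s(g,b))$ is then large in $\cA$.

By dyadic pigeonholing, we may assume that these pairs are distributed evenly, up to a factor $2$, over their set $S$ of values $s(g,b)$. Cauchy--Schwarz gives $\mathsf E(\cA,S)\ga\#\cA\,(\#S)^2$. Let $J$ and $\cA_1\subset\cA$ be given by (A3).

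Call a subset of $\RR^w$ \textit{absorbed} if it is covered by $\la1$ translates of $J+\BB_\Delta$. Sums and differences of boundedly many absorbed sets are absorbed. We have shown that $\#(\cA_1+J)\la\#\cA_1$, and that there is a large set $\mathcal E\subset\cG\times\cB$ such that
\begin{equation}\label{edges}
\{gb:(g,b)\in\mathcal E\}\text{ is absorbed.}
\end{equation}

\subsection{A potential on convex bodies}

Here and below, a \textit{body} is a convex body in $\RR^w$ symmetric about $0$. Entropies are not normalized, and $O(1)$ depends only on the dimensions. Let $\xi$ be uniform on $\cA_1$. For each body $C$, use John's theorem to fix a tiling of $\RR^w$ by translates of a parallelepiped comparable to $C$. Let $[\xi]_C$ be the tile containing $\xi$. Put $\varepsilon=\kappa/(2w)$ and
\[
\Phi(C)=H([\xi]_C)+\log|C|,\qquad\Psi(D)=\inf_{C\supset D}\big(\Phi(C)-\varepsilon\log|C|\big).
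\]

The function $\Psi$ is increasing, and $\Psi(tD)\le\Psi(D)+w\log t+O(1)$ for $t\ge1$. If $D\subset D'$, then $D'\subset tD$ with $t\lesssim|D'|/|D|$. Hence
\begin{equation}\label{lip}
\Psi(D')\le\Psi(D)+w\log(|D'|/|D|)+O(1).
\end{equation}

Next suppose that $\BB_\rho\subset D\subset C$, with $\Delta\le\rho\le1$. By Lemma \ref{unif}(a), some large $\cA'\subset\cA_1$ has $\log|\cA'+2C|\le\Phi(C)+o(N)$. So (i) gives $\Phi(C)\ge\Phi(\BB_\rho)+\kappa\log(\diam C/\rho)-o(N)$. Since $|C|/|\BB_\rho|\le(\diam C/\rho)^w$, we obtain
\begin{equation}\label{coer}
\Psi(D)\ge\Psi(\BB_\rho)+\tfrac\kappa2\log(\diam D/\rho)-o(N).
\end{equation}

The next lemma says that absorbed segments cost almost nothing. It is essential that the error in \eqref{free} is $O(1)$ rather than $o(N)$.

\begin{lem}\label{key}
Let $S\subset\Delta\ZZ^m$ have tame elements, with $\#S\ga\Delta^{-m}$. Let $f:\RR^m\to\RR^w$ be tame and linear, and let $e:S\to\RR^w$ be such that $\{fs+e(s):s\in S\}$ is absorbed. Then all but $o(N)$ integers $i\in[0,N]$ have the following property. If a body $D$ contains $\BB_{\Delta(1+|f|)}$, and contains $e(s)-e(s')$ whenever $s,s'$ lie in a common dyadic $2^{-i}$-cube, then
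\begin{equation}\label{free}
\Psi\big(D+2^{-i}f(\BB_1)\big)\le\Psi(D)+O(1).
\end{equation}
\end{lem}

\begin{proof}
Let $s$ be uniform on $S$ and independent of $\xi$. Write $s_i$ for the dyadic $2^{-i}$-cube containing $s$. Let $\zeta$ be the sum of $\xi$ and the rounding of $fs+e(s)$ to $\Delta\ZZ^w$. This variable takes $\la\#\cA_1$ values, while $H(\zeta\mid s)=\log\#\cA_1$. Hence $H(s\mid\zeta)\ge mN-o(N)$.

So the nonnegative numbers $m-H(s_{i+1}\mid s_i,\zeta)$, for $0\le i<N$, have sum $o(N)$. By the one-sided maximal inequality, all but $o(N)$ values of $i$ satisfy
\begin{equation}\label{max}
H(s_{i+p}\mid s_i,\zeta)\ge mp-\varepsilon p/2\qquad\text{for all }0\le p\le N-i.
\end{equation}

Fix such an $i$ and a body $C\supset D$, and put $C'=C+2^{-i}f(\BB_1)$. Let $p\ge0$ be least such that $2^{-i-p}f(\BB_1)\subset C$. Then $p\le N-i$ and $\log(|C'|/|C|)\ge p-O(1)$.

Given $s_{i+p}$, the vector $\zeta-\xi$ lies in a translate of $O(1)C$. Thus $H([\zeta]_C,s_{i+p}\mid s_i)\le mp+H([\xi]_C)+O(1)$, and \eqref{max} gives
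\begin{equation}\label{up}
H([\zeta]_C\mid s_i)\le H([\xi]_C)+\varepsilon p/2+O(1).
\end{equation}
Given $s_i$, the vector $\zeta-\xi$ lies in a translate of $O(1)C'$. So $[\zeta]_C$ leaves $O(1)$ possibilities for $[\xi]_{C'}$, and
\begin{equation}\label{down}
H([\zeta]_C\mid s_i)\ge H([\xi]_{C'})+H([\zeta]_C\mid\xi,s_i)-O(1).
\end{equation}

Choose coordinates on $\RR^w$ in which $C$ is comparable to the unit ball. The singular values $a_\nu$ of $2^{-i}f$ are then $\lesssim2^p$, and $|C'|/|C|\sim\prod_\nu\max(1,a_\nu)$. Hence, given $\xi$ and $s_i$, each value of $[\zeta]_C$ is compatible with $\lesssim2^{mp}|C|/|C'|$ values of $s_{i+p}$. By \eqref{max} and the independence of $s$ and $\xi$,
\[
H([\zeta]_C\mid\xi,s_i)\ge\log(|C'|/|C|)-\varepsilon p/2-O(1).
\]
Together with \eqref{up} and \eqref{down}, this gives $\Phi(C')\le\Phi(C)+\varepsilon p+O(1)$. Therefore
\[
\Phi(C')-\varepsilon\log|C'|\le\Phi(C)-\varepsilon\log|C|+O(1).
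\]
Take the infimum over $C$.
\end{proof}

\begin{cor}\label{noseg}
In Lemma \ref{key}, if $|e|\la\rho$ with $\Delta\le\rho\le\Delta^{1/4}$, then $|f|\la\rho$.
\end{cor}

\begin{proof}
Take a non-exceptional $i=o(N)$, and let $D$ be a ball of radius $\approx\rho$. Compare \eqref{free} with \eqref{coer}.
\end{proof}

\subsection{Additive structure}

View $\mathcal E$ as a bipartite graph. After discarding elements of low degree, each $b\in\cB$ has $\ga\#\cG$ neighbours.

Consider the quadruples in $\cB$ with $y_1+y_2=y_3+y_4$. By (ii) there are $\la\Delta^k(\#\cB)^4$ of them. By Cauchy--Schwarz, each large subset of $\cB$ contains $\ga\Delta^k(\#\cB)^4$ of them. Applying this to the neighbourhoods of the elements of $\cG$, we find that $\ga\Delta^k(\#\cB)^4$ of these quadruples have $\ga\#\cG$ common neighbours. For such a quadruple, the vectors
\[
g(b_1+b_2-b_3-b_4)=\sigma(z_1+z_2-z_3-z_4),
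\]
with $g$ a common neighbour, form an absorbed set by \eqref{edges}. Corollary \ref{noseg} gives $|z_1+z_2-z_3-z_4|\la\Delta$. Each value of $b_1+b_2-b_3-b_4$ is taken at most $\mathsf E(\cB,\cB)$ times, so
\[
\mathsf E(\cB,\cB)\ga\Delta^k(\#\cB)^4\ga(\#\cB)^3.
\]
If $k=0$, this forces $\#\cB\la1$, and the proposition is trivial. So assume $k\ge1$. By (A2), some large $\cB_1\subset\cB$ has $\#(\cB_1+\cB_1)\la\#\cB_1$.

The graph $\mathcal E\cap(\cG\times\cB_1)$ is still large. Repeat the argument with the two sides exchanged. For a quadruple with $\sigma_1+\sigma_2=\sigma_3+\sigma_4$, a large common neighbourhood has $\ga\Delta^{-k}$ values of $y$, so Corollary \ref{noseg} applies to $f=F_1+F_2-F_3-F_4$. We obtain a large $\cG_1\subset\cG$ with $\#(\cG_1+\cG_1)\la\#\cG_1$, such that $\mathcal E\cap(\cG_1\times\cB_1)$ is large.

Delete vertices of low degree until every vertex of this graph has a large neighbourhood. By (A1), \eqref{edges} and bilinearity,
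\begin{equation}\label{all}
g\cB_1\text{ and }\cG_1b\text{ are absorbed, uniformly for all }g\in\cG_1\text{ and }b\in\cB_1.
\end{equation}
The same then holds with $\cG_1$ and $\cB_1$ replaced by sums and differences of boundedly many copies of themselves.

\subsection{Real multipliers}

For $\lambda\in[0,1]$, a \textit{$\lambda$-pair in $\cG$} consists of $(\sigma,F),(\sigma',F')\in\cG_1-\cG_1$ with $|\sigma'-\lambda\sigma|\le\Delta$. Its \textit{size} is $|\sigma|$ and its \textit{defect} is $F'-\lambda F$. A \textit{$\lambda$-pair in $\cB$} consists of $(y,z),(y',z')\in\cB_1-\cB_1$ with $|y'-\lambda y|_\infty\le\Delta$. Its size is $|y|_\infty$ and its defect is $z'-\lambda z$. Put
\[
\Lambda_{-1}=\emptyset,\qquad\Lambda_q=2^{-2^q}\ZZ\cap[0,1]\quad(0\le q\le q_*),\qquad q_*=\lceil\log N\rceil.
\]
For $q\ge1$, each element of $\Lambda_q$ has the form $\lambda_1+\lambda_2\lambda_3$ with all $\lambda_\nu\in\Lambda_{q-1}$.

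Let $0\le i\le N/4$, and consider the $\lambda$-pairs of size at most $2^{1-i}$ with $\lambda\in\Lambda_q$. Let $D_q(i)$ be the convex hull of $\BB_{2^{-i}\Delta^{1/4}}$ and the sets $f(\BB_1)$, where $f$ runs over the defects of these pairs in $\cG$. Let $D'_q(i)$ be the convex hull of the same ball and the defects of these pairs in $\cB$. These bodies increase with $q$. For $0\le i,i'\le N/4$ put
\[
\psi_q(i,i')=\Psi\big(2^{-i'}D_q(i)\big),\qquad\psi'_q(i,i')=\Psi\big(2^{-i}D'_q(i')\big).
\]
All the bodies in this display contain $\BB_{\Delta^{3/4}}$.

\begin{lem}\label{step}
Uniformly in $0\le q\le q_*$, the following hold.
\begin{enumerate}[(a)]
\item For each $i'$, all but $o(N)$ values of $i$ satisfy $\psi'_q(i,i')\le\psi_{q-1}(i,i')+O(1)$.
\item For each $i$, all but $o(N)$ values of $i'$ satisfy $\psi_q(i,i')\le\psi'_{q-1}(i,i')+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\lambda\in\Lambda_q$. We first construct a set $S\subset\Delta\ZZ$ with $\#S\ga\Delta^{-1}$ and, for $s\in S$, elements $g(s)=(s,F(s))$ and $g'(s)=(\lambda s+O(\Delta),F'(s))$. Each will be a signed sum of at most four elements of $\cG_1$. We require the function $e_0=F'-\lambda F$ to satisfy
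\begin{equation}\label{e0}
(e_0(s)-e_0(\tilde s))(\BB_1)\subset3D_{q-1}(i)\qquad\text{whenever }|s-\tilde s|\le2^{-i}.
\end{equation}
If $q=0$, then $2\lambda\in\{0,1,2\}$. We use the pairs $(2g,2\lambda g)$ with $g\in\cG_1$, for which $e_0=0$.

If $q\ge1$, write $\lambda=\lambda_1+\lambda_2\lambda_3$ as above. Sort the quadruples $(g_0,\dots,g_3)\in\cG_1^4$ by the dyadic $\Delta$-cube containing
\[
(\sigma_1-\lambda_1\sigma_0,\ \sigma_3-\lambda_3\sigma_0,\ \sigma_2-\lambda_2\sigma_3).
\]
Some class has $\ga\Delta^{-1}$ members, and $O(1)$ members share each value of $\sigma_0$. Keep one member for each value, and subtract a fixed member from all of them. Put $s=\sigma_0$, $g(s)=g_0$ and $g'(s)=g_1+g_2$. Then
\[
e_0=(F_1-\lambda_1F_0)+(F_2-\lambda_2F_3)+\lambda_2(F_3-\lambda_3F_0).
\]
If $|s-\tilde s|\le2^{-i}$, the difference of the two quadruples consists of a $\lambda_1$-pair, a $\lambda_2$-pair and a $\lambda_3$-pair, each of size at most $2^{1-i}$. This proves \eqref{e0}.

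Now let $b=(y,z)$ and $b'$ form a $\lambda$-pair in $\cB$, with size at most $2^{1-i'}$ and defect $f$. Direct expansion gives
\[
g(s)b'-g'(s)b=sf-e_0(s)y+O(\Delta^{1-o(1)}).
\]
By \eqref{all}, these vectors form an absorbed set as $s$ varies. By \eqref{e0} and Lemma \ref{key}, all but $o(N)$ values of $i$ satisfy
\[
\Psi(D+2^{-i}[-f,f])\le\Psi(D)+O(1)\qquad\text{for every body }D\supset O(1)2^{-i'}D_{q-1}(i).
\]

Among the points that generate $D'_q(i')$, choose $w$ with maximal determinant. By Cramer's rule, $D'_q(i')$ lies in the sum of the $w$ symmetric segments they span. Each chosen point is a defect or lies in $\BB_{2^{-i'}\Delta^{1/4}}$, and none depends on $i$. Applying the last inequality at most $w$ times proves (a).

For (b), keep one element of $\cB_1$ for each of its $\ga\Delta^{-k}$ values of $y$. The same construction gives $S\subset\Delta\ZZ^k$ with $\#S\ga\Delta^{-k}$ and elements $b(s)=(s,z(s))$ and $b'(s)=(\lambda s+O(\Delta),z'(s))$. The function $e_0=z'-\lambda z$ varies by at most $3D'_{q-1}(i')$ on each dyadic $2^{-i'}$-cube. If $g=(\sigma,F)$ and $g'$ form a $\lambda$-pair in $\cG$ with defect $f$, then
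\[
g'b(s)-gb'(s)=fs-\sigma e_0(s)+O(\Delta^{1-o(1)}).
\]
We finish as before, using Lemma \ref{key} with $m=k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
Let $m_q$ be the average of $\max(\psi_q,\psi'_q)$ over $(i,i')$. Put $v_q(i)=\log(|D_q(i)|/|D_{q-1}(i)|)$, and define $v'_q(i')$ similarly. At a pair that is exceptional in Lemma \ref{step}(b), the bound \eqref{lip} still gives $\psi_q\le\psi_{q-1}+wv_q(i)+O(1)$. This loss does not depend on $i'$, and for each $i$ it occurs for only $o(N)$ values of $i'$. The same reasoning applies to $\psi'_q$. Therefore
\[
m_q-m_{q-1}\le O(1)+o(1)\big(\operatorname{avg}_iv_q(i)+\operatorname{avg}_{i'}v'_q(i')\big).
\]
The volume terms telescope. Since all defects are tame, their sum over $q$ is $O(N)$. Hence
\[
m_{q_*}-m_{-1}\le O(\log N)+o(N)=o(N).
\]

At stage $-1$, both bodies are the ball of radius $2^{-i-i'}\Delta^{1/4}$. So \eqref{coer} shows that the nonnegative numbers $\log(2^i\Delta^{-1/4}\diam D_{q_*}(i))$ have average $o(N)$. By Markov's inequality there is $i=o(N)$ with
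\[
\diam D_{q_*}(i)\la\Delta^{1/4}.
\]

Choose a large $\cG'\subset\cG_1$ whose $\sigma$-coordinates lie in an interval of length $2^{-i}$. Let $g_0\in\cG'$ have the least $\sigma$, and let $(\sigma_1,F_1)\in\cG'-g_0$ have the greatest. Then $\sigma_1\ga1$, so $F_*=F_1/\sigma_1$ is tame. The spacing of $\Lambda_{q_*}$ is at most $\Delta$. So $(\sigma_1,F_1)$ forms a $\lambda$-pair with each $(\sigma,F)\in\cG'-g_0$, for some $\lambda\in\Lambda_{q_*}$. It follows that $|F-\sigma F_*|\la\Delta^{1/4}$, which is the first conclusion.

For $b=(y,z)\in\cB_1-\cB_1$ and $g\in\cG'-g_0$, we now have
\[
gb=\sigma(z+F_*y)+O(\Delta^{1/4-o(1)}).
\]
By \eqref{all} and Corollary \ref{noseg}, $|z+F_*y|\la\Delta^{1/4}$. Take $\cB'=\cB_1$.
\end{proof}

\section{Proof of Theorem \ref{goal}}\label{pf}

By Lemma \ref{flat}, it suffices to exclude the twisting case. Assume that it occurs, and use the notation of Lemma \ref{twist}. We shall apply Proposition \ref{lin} and contradict the maximality of $Z$.

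\medskip\noindent\textit{Step 1: plates.}
Let $p(x)$ be the value of $[x_Z]_{\beta_0}$ at the centre of the cube $[x]_{\beta_0}$. We call the fibres of $p$ \textit{plates}. They are unions of $\delta^{\beta_0}$-cubes, and $p$ and $[x_Z]_{\beta_0}$ determine each other. Fix a point $x^p$ in each plate. Round the vectors $\theta^{-1}(X(x)-X(x^p))$ and $(y,z)$ down to the $\Delta$-lattice, and call the results $\xi(x)$ and $b(x)$. The vector $\xi$ is bounded and $b$ is tame.

For a random point of any dense subset of $P$ and $0\le\alpha\le\ell$, Lemma \ref{indep} gives
\[
\HH(p)=\varphi(\beta_0),\qquad\HH(p,[\xi]_\alpha)=\varphi(\beta_0+\alpha),\qquad\HH([y]_\ell\mid p)=k\ell.
\]
Since $[x]_{\beta_0}$ determines $(p,b)$, the bound \eqref{low} gives $\HH(\xi\mid p,b)=\HH(\xi\mid p)$.

Apply Lemma \ref{unif}(b) on $P$ to the functions $p$, $(p,\xi)$, $(p,b)$, $(p,\xi,b)$, $(p,[y]_\ell)$, and $(p,[\xi]_\alpha)$ for rational $\alpha\le\ell$. We obtain a dense $P'\subset P$ that meets $\approx\delta^{-\varphi(\beta_0)}$ plates, each in measure $\approx\delta^{\varphi(\beta_0)}$. For such a plate, let $\cA_p$ and $\cB_p$ be the sets of values of $\xi$ and $b$ on $P'\cap p$. Then
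\begin{equation}\label{count}
\cN(\cA_p,\delta^\alpha)\approx\delta^{\varphi(\beta_0)-\varphi(\beta_0+\alpha)}\qquad(0\le\alpha\le\ell).
\end{equation}
Each value of $y$ is taken by $\la\Delta^k\#\cB_p$ elements of $\cB_p$. Moreover, $(\xi,b)$ takes $\approx\#\cA_p\#\cB_p$ values on $P'\cap p$, and its fibres have the same measure up to a factor $\approx1$.

\medskip\noindent\textit{Step 2: heights.}
By Lemma \ref{base}, the set $P'\cap E_t$ is dense for $\ga r/\delta$ heights $t\in\Theta\cap[t_0,t_0+r]$. After discarding those nearest to $t_0$, we have $(t-t_0)/r\ga1$. Each $\Delta$-interval then contains $\sigma_t$ for $\la\Delta r/\delta$ of these heights. So we can select $\ga\Delta^{-1}$ of them whose values $\sigma_t$ are $2\Delta$-separated. Let $g_t$ be $(\sigma_t,F_t)$ rounded to the $\Delta$-lattice, and let $\cG$ be the set of these $g_t$.

Fix a selected $t$ and a random point of $P'\cap E_t$. On a plate, $M_tx_Z$ varies by $\la r\theta$. So \eqref{model} shows that $p$ determines $[X_t]_{\beta_0}$. It also shows that $p$ and $[X_t]_{\beta_0+\ell}$ together determine $[\xi+g_tb]_\ell$. By \eqref{eq},
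\[
\HH(p,[\xi+g_tb]_\ell)\le\varphi(\beta_0+\ell).
\]
By Lemma \ref{unif}(a), this pair takes $\la\delta^{-\varphi(\beta_0+\ell)}$ values on a dense subset of $P'\cap E_t$. In view of Step 1, there are then $\ga\delta^{-\varphi(\beta_0)}$ plates for which hypothesis (iii) of Proposition \ref{lin} holds for $\cA_p$, $\cB_p$ and $g_t$.

Averaging over $t$, we find a set $\mathcal P$ of $\ga\delta^{-\varphi(\beta_0)}$ plates, and large sets $\cG_p\subset\cG$ for $p\in\mathcal P$, such that $(\cA_p,\cB_p,\cG_p)$ satisfies (ii) and (iii). The plates are disjoint. So, after discarding half of them, $\mu(p)\la\delta^{\varphi(\beta_0)}\approx\mu(P'\cap p)$ for all $p\in\mathcal P$.

\medskip\noindent\textit{Step 3: hypothesis (i).}
Put $\kappa=\min(1,h(w-1)-h+1)$, which is positive by \eqref{choice}. Let $p\in\mathcal P$ and let $\cA'\subset\cA_p$ be large. The set $\{x\in P'\cap p:\xi(x)\in\cA'\}$ has measure $\ga\mu(p)$, so it is dense at level $\beta_0$. Let $x$ be a random point of it.

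Suppose that $\rho=\delta^{\alpha+o(1)}$ and $|f|=\delta^{\alpha'+o(1)}$, with $0\le\alpha'\le\alpha\le\ell$. Let $V$ be the hyperplane in $W$ orthogonal to $f$. By \eqref{low},
\begin{align*}
\HH([\xi]_{\alpha'},[\Pi_V\xi]_\alpha)&\ge\HH([X]_{\beta_0+\alpha'}\mid[x]_{\beta_0})+\HH([\Pi_Va]_{\beta_0+\alpha}\mid[x]_{\beta_0+\alpha'})\\
&\ge\varphi(\beta_0+\alpha)-\varphi(\beta_0)-(1-\kappa)(\alpha-\alpha').
\end{align*}
Choose one point of $\cA'$ for each value of the pair on the left. The translates of $\BB_\rho+[0,1]f$ by these points have overlap $\la1$ and volume $\sim|f|\rho^{w-1}$. Comparing with \eqref{count}, we get
\[
|\cA'+\BB_\rho+[0,1]f|\ga(|f|/\rho)^\kappa\,|\cA_p+\BB_\rho|.
\]
The case $|f|>1$ follows from the case $|f|=1$, because $\cA_p$ is bounded and $\kappa\le1$. So (i) holds.

\medskip\noindent\textit{Step 4: the contradiction.}
For each $p\in\mathcal P$, Proposition \ref{lin} gives a tame $F_*^p$ and large sets $\cG'_p\subset\cG$ and $\cB'_p\subset\cB_p$. Each $\cG'_p$ contains $\ga\Delta^{-2}$ pairs with $|\sigma-\sigma'|\ga1$, while $\#\cG\lesssim\Delta^{-1}$. So a single such pair lies in $\cG'_p$ for a large set of $p\in\mathcal P$. Put $F_*=(F-F')/(\sigma-\sigma')$ for this pair. For these plates, $|F_*^p-F_*|\la\Delta^{1/4}$.

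Let $P''$ be the set of $x\in P'$ that lie in one of these plates and have $b(x)\in\cB'_p$. This set is dense, and on it $p$ determines $[z+F_*y]_{\ell/4}$.

Since $R_j$ is not negligible, some coordinate $e(x)$ of $z+F_*y=R_jy'+F_*y$ is linearly independent, over $\FF$, of the coordinates of $x_Z$. Let $Z'$ be spanned by $Z$ and the functional $e$. Then $\dim Z'>\dim Z$, and $x_{Z'}$ is a tame linear function of $(x_Z,e(x))$. For a random point of $P''$, Lemma \ref{indep}(b) gives
\[
\HH([e(x)]_{\ell/4}\mid[x_Z]_{\ell/4})=\HH([e(x)]_{\ell/4}\mid p)=0.
\]
Hence $\HH([x_{Z'}]_{\ell/4})\le\varphi(\ell/4)$. By Lemma \ref{unif}(a), the subspace $Z'$ satisfies \eqref{Z} on a dense subset of $P''$, with $\ell/4$ in place of $c$. This contradicts the maximality of $Z$.

So the twisting case does not occur, and \eqref{aim} holds. This proves Theorem \ref{goal}, and with it Theorem \ref{main} and Corollary \ref{dimcor}.\qed

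\begin{thebibliography}{99}

\bibitem{davies} R. O. Davies, Some remarks on the Kakeya problem, \textit{Proc. Cambridge Philos. Soc.} 69 (1971), 417--421.

\bibitem{gkz} L. Guth, N. H. Katz and J. Zahl, On the discretized sum-product problem, \textit{Int. Math. Res. Not.} (2021).

\bibitem{gwz} L. Guth, H. Wang and J. Zahl, A streamlined proof of the Kakeya set conjecture in $\RR^3$, arXiv:2601.14411.

\bibitem{gz} L. Guth and J. Zahl, Polynomial Wolff axioms and Kakeya-type estimates in $\RR^4$, \textit{Proc. London Math. Soc.} 117 (2018), 192--220.

\bibitem{hoch} M. Hochman, On self-similar sets with overlaps and inverse theorems for entropy in $\RR^d$, arXiv:1503.09043.

\bibitem{hs} M. Hochman and P. Shmerkin, Local entropy averages and projections of fractal measures, \textit{Ann. of Math.} 175 (2012), 1001--1059.

\bibitem{klt} N. H. Katz, I. \L aba and T. Tao, An improved bound on the Minkowski dimension of Besicovitch sets in $\RR^3$, \textit{Ann. of Math.} 152 (2000), 383--446.

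\bibitem{kz} N. H. Katz and J. Zahl, A Kakeya maximal function estimate in four dimensions using planebrushes, \textit{Rev. Mat. Iberoam.} 37 (2021), 317--359.

\bibitem{kul} N. Kulkarni, A Kakeya estimate for sticky sets using a planebrush, arXiv:2611.41538.

\bibitem{lpsw} C.-K. Lai, Y. Pang, R. Sethi and C. Wang, The Kakeya problem for codimension-two planes in $\RR^n$, arXiv:2610.10603.

\bibitem{openai} OpenAI, Every four-dimensional Kakeya set has full Hausdorff dimension, preprint, September 2026, \url{github.com/openai/math}.

\bibitem{orp} T. Orponen, On the projections of Ahlfors regular sets in the plane, arXiv:2410.06872.

\bibitem{rc} M. Rai Choudhuri, An improved bound on the Hausdorff dimension of sticky Kakeya sets in $\RR^4$, \textit{Rev. Mat. Iberoam.} 42 (2026); arXiv:2410.23579.

\bibitem{tv} T. Tao and V. Vu, \textit{Additive Combinatorics}, Cambridge University Press, 2006.

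\bibitem{wz1} H. Wang and J. Zahl, Sticky Kakeya sets and the sticky Kakeya conjecture, \textit{J. Amer. Math. Soc.} 39 (2026), 515--585.

\bibitem{wz2} H. Wang and J. Zahl, The Assouad dimension of Kakeya sets in $\RR^3$, \textit{Invent. Math.} 241 (2025), 153--206.

\bibitem{wz3} H. Wang and J. Zahl, Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions, arXiv:2502.17655.

\bibitem{wzak} H. Wang and D. Zakharov, preprint on sticky Kakeya sets in $\RR^4$, 2026; as described in \cite[Section 1]{lpsw}.

\bibitem{wolff} T. Wolff, An improved bound for Kakeya type maximal functions, \textit{Rev. Mat. Iberoam.} 11 (1995), 651--674.

\bibitem{wu} M. Wu, Projection theorems with countably many exceptions and applications to the exact overlaps conjecture, preprint, 2025.

\bibitem{zahl} J. Zahl, A survey of the Kakeya conjecture, 2000--2025, arXiv:2512.09397.

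\end{thebibliography}

\end{document}
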